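\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsmath}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thm1}{Theorem A}
\newtheorem*{thm2}{Theorem B}
\newtheorem*{thm3}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}

\title{Nilpotent collapsing without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study collapsed spaces under hypotheses on their covering spaces that involve no curvature.

Our first main result is a Margulis lemma for homotopy types. If a local cover of a finite-dimensional length space is doubling and uniformly locally contractible at one point, then the inclusion of a ball of definite size into the unit ball factors, up to homotopy, through an infranilmanifold. Nothing is assumed below a fixed scale, and the space need not be a manifold. As consequences, we obtain curvature-free forms of Gromov's almost flat manifold theorem and of his Betti number theorem.

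For closed aspherical manifolds we need only an upper bound on the volume of balls of radius seven diameters in the universal cover. This bound controls the Betti numbers over every field. Under it, collapse to dimension $k$ forces a commensurated nilpotent subgroup of rank at least $n-k$. Only finitely many homotopy types have no nontrivial commensurated nilpotent subgroup.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask how much of the nilpotent structure of a collapsed space is forced by the growth and the topology of its covering spaces alone.

We begin with the case of bounded sectional curvature, where the theory rests on two theorems.

\begin{theorem}[Almost flat manifolds, \cite{Gromov78,Ruh}]\label{flat}
There is $\epsilon(n)>0$ such that every closed $n$-manifold with $|\sec|\le 1$ and diameter less than $\epsilon(n)$ is diffeomorphic to an infranilmanifold.
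\end{theorem}

\begin{theorem}[Local structure, \cite{CFG,GMR}]\label{local}
There is $\delta(n)>0$ with the following property. For every point $x$ of a complete $n$-manifold with $|\sec|\le 1$, some open set between $B_{\delta(n)}(x)$ and $B_1(x)$ is diffeomorphic to a vector bundle over an infranilmanifold.
\end{theorem}

Under a lower Ricci bound both statements fail \cite{Anderson}. What survives is the effect on fundamental groups: by Kapovitch and Wilking \cite{KW}, the image of $\pi_1(B_\delta(x))$ in $\pi_1(B_1(x))$ has a nilpotent subgroup of bounded index.

To recover the topology, Rong proposed to assume in addition that local universal covers are non-collapsed. With this assumption, Theorem~\ref{flat} was proved for manifolds in \cite{HKRX,Rong}. Wang \cite{Wang24} proved it for RCD spaces, together with a fibration theorem over smooth limits; see also \cite{ZZ}. Kapovitch \cite{Kap} treated mixed curvature bounds. More recently, Wang constructed singular fibrations when the local covers are Reifenberg flat \cite{Wang26a}. He also proved stability of non-collapsed universal covers under a lower sectional bound \cite{Wang26b}.

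Each of these proofs uses curvature to control the covering space, through Ricci flow, splitting maps, strainers or Perelman's stability theorem. We keep only two consequences of that control: doubling and local contractibility.

Throughout, $K\ge 2$ is an integer and $\rho:(0,\infty)\to(0,\infty)$ is a nondecreasing function with $\rho(t)\ge t$ and $\rho(t)\to0$ as $t\to0$. A \emph{$d$-space} is a proper length space which is an absolute neighborhood retract (ANR) of covering dimension at most $d$.

\begin{defn}\label{tame}
A $d$-space $X$ is \emph{$(K,\rho)$-tame at $x$ above the scale $\delta$} if there is a connected regular covering $(Y,y)\to(B_1(x),x)$, with the lifted length metric, such that for all $t\ge\delta$:
\begin{enumerate}
\item[(D)] if $2t\le1$, then $B_{2t}(y)$ is a union of $K$ sets of diameter less than $t$;
\item[(C)] if $\rho(t)\le1$, then the inclusion $B_t(y)\to B_{\rho(t)}(y)$ is null-homotopic.
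\end{enumerate}
\end{defn}

Only balls centered at $y$ enter the definition, and $X$ itself may be arbitrarily collapsed. Our first main result is the homotopy form of Theorem~\ref{local} in this generality.

\begin{thm1}
Given $d,K,\rho$ and $r\in(0,1]$, there are $\delta=\delta(d,K,\rho,r)\in(0,r)$ and $C=C(K)$ such that the following holds. If a $d$-space $X$ is $(K,\rho)$-tame at $x$ above the scale $\delta$, then the inclusion $B_\delta(x)\to B_r(x)$ is homotopic to a composition
$$
B_\delta(x)\longrightarrow N\longrightarrow B_r(x),
$$
where $N$ is a closed infranilmanifold. The dimension of $N$ and the order of its holonomy group are at most $C$.
\end{thm1}

Here a point counts as an infranilmanifold. For fundamental groups, a Margulis lemma under a packing condition is due to Breuillard, Green and Tao \cite{BGT}. Theorem~A controls the whole homotopy class of the inclusion.

\begin{remark}
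After rescaling, tameness holds in the following cases:
\begin{enumerate}
\item manifolds with $|\sec|\le1$, by \cite{CFG};
\item manifolds with $\sec\ge-1$ and non-collapsed local covers, by \cite{GP};
\item RCD spaces with Reifenberg flat local covers.
\end{enumerate}
Unlike these hypotheses, it survives bi-Lipschitz changes of the metric, with controlled constants. Uniform local contractibility has long been used in place of curvature in the non-collapsed theory; see \cite{GPW}.
\end{remark}

Our second main result is an almost flat theorem with no curvature, no measure and no smooth structure.

\begin{thm2}
Given $d,K,\rho$, there is $\epsilon>0$ such that the following holds. Let $X$ be a compact $d$-space with $\diam(X)<\epsilon$ which is $(K,\rho)$-tame at some point above the scale $\epsilon$. Then $X$ is homotopy equivalent to an infranilmanifold with holonomy of order at most $C(K)$. If $X$ is a closed topological manifold, then it is homeomorphic to that infranilmanifold.
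\end{thm2}

\begin{remark}
Neither condition in Definition~\ref{tame} can be dropped. The universal cover of a shrunken hyperbolic manifold satisfies (C), and that of a shrunken $S^1\times S^2$ satisfies (D).

Nor can the conclusion be improved to a diffeomorphism. The connected sum of a torus with an exotic sphere is bi-Lipschitz to a flat torus, so its shrunken copies are uniformly tame.
\end{remark}

We also obtain an analogue of the Betti number theorem of \cite{Gromov81}. The bound does not deteriorate under collapse.

\begin{corollary}\label{betti}
Given $d,K,\rho$, there are $\epsilon>0$ and $C$ such that the following holds. Let $X$ be a compact $d$-space which is $(K,\rho)$-tame at every point above the scale $\epsilon$, and which is covered by $\nu$ unit balls. Then $\sum_j b_j(X;\mathbb F)\le C\nu$ for every field $\mathbb F$.
\end{corollary}

\medskip

Next we turn to aspherical manifolds, whose collapse was studied by Fukaya \cite{Fukaya} under two-sided curvature bounds. Under a lower Ricci bound and an upper diameter bound, almost flatness and finiteness of fundamental groups modulo nilpotent normal subgroups were proved in \cite{KW}. Under the same bounds, Zamora \cite{ZamoraAsph} showed that collapse produces a normal abelian subgroup.

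In this class we replace both (D) and (C) by one inequality. Recall that $L\le\Gamma$ is \emph{commensurated} if $L\cap gLg^{-1}$ has finite index in $L$ for all $g\in\Gamma$. The Urysohn width $\mathrm{UW}_k(M)$ is the infimum of all $w$ such that $M$ has an open cover of multiplicity at most $k+1$ by sets of diameter less than $w$. It tends to zero along any sequence that converges to a compact $k$-dimensional space.

\begin{thm3}
Given $n,V$, there are $\epsilon>0$ and $C$ such that the following holds. Let $M$ be a closed aspherical Riemannian $n$-manifold with
$$
\diam(M)\le D,\qquad \vol B_{7D}(\tilde x)\le VD^n\quad\text{for all }\tilde x\in\widetilde M .
$$
Then $\pi_1(M)$ has a finitely generated commensurated nilpotent subgroup $L$, and:
\begin{enumerate}
\item $\sum_j b_j(M;\mathbb F)\le C$ for every field $\mathbb F$;
\item if $\mathrm{UW}_k(M)<\epsilon D$, then $\rank L\ge n-k$;
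\item if $\diam(M)<\epsilon D$, then $[\pi_1(M):L]\le C$ and $M$ is homeomorphic to an infranilmanifold;
\item if $L$ is trivial, then $\vol(M)\ge\epsilon D^n$ and $M$ has one of at most $C$ homotopy types.
\end{enumerate}
\end{thm3}

The hypothesis is a lower bound on macroscopic scalar curvature. It follows from a lower Ricci bound, but it allows arbitrary local geometry. Hypotheses of this type were used to bound $L^2$-Betti numbers and simplicial volume in \cite{BS}. Finiteness theorems under an entropy bound, for hyperbolic groups and related classes, are proved in \cite{BCGS}.

\begin{remark}
We do not obtain the full collapsing theory.
\begin{enumerate}
\item Theorem~A gives a homotopy factorization. It does not give a fibration or a nilpotent Killing structure.
\item Theorem~A does not cover all spaces with a lower Ricci bound and non-collapsed local covers, because these can violate (C) \cite{Perelman}.
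\item We do not prove that $L$ in Theorem~C can be taken normal. If $\pi_1(M)$ is residually finite, then a normal nilpotent subgroup contains a finite index subgroup of $L$, by \cite{CKRW}.
\end{enumerate}
\end{remark}

\medskip

We now sketch the proof of Theorem~A. The orbit of the local deck group can have long relations and can return close to itself many times. So we do not try to approximate the cover by a Lie group. Instead we form an abstract group $\Gamma$ from the short loops and their short relations. It has polynomial growth with uniform constants.

The main step is Theorem~\ref{rips}. It says that the Rips complexes of such a group become highly connected after a \emph{bounded} increase of the parameter, and that its finite subgroups are conjugate into a bounded ball. We prove it by induction on dimension and on scale, from the contractibility of all scaling limits of $\Gamma$. These limits were studied in \cite{TT,Zamora}, and a related uniform statement about presentations is proved in \cite{EH}.

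Condition (C) forces small finite subgroups of the deck group to be trivial. Hence we can remove all torsion from $\Gamma$ by adding boundedly many rounds of short relations. The resulting group is the fundamental group of $N$, and (C) lets us map its Rips complex back into the cover.

\section{Preliminaries}

\subsection{Approximate groups and growth}

By the rank of a finitely generated virtually nilpotent group we mean its Hirsch length. A finite symmetric set $A\ni e$ in a group is a \emph{$K$-approximate group} if $A^2\subset FA$ for a symmetric set $F$ with $|F|\le K$.

\begin{theorem}[{\cite[Theorem 1.6]{BGT}}]\label{bgt}
A $K$-approximate group in a torsion-free group is covered by at most $C(K)$ left cosets of a finitely generated nilpotent subgroup.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{BT}, \cite[Corollary 11.2]{BGT}}]\label{growth}
For every $K_1$ there are $n_0,\lambda,h\in\mathbb N$ with the following property. Let $S\ni e$ be a finite symmetric generating set of $\Gamma$ with $|S^{3n}|\le K_1|S^n|$ for some $n\ge n_0$. Then:
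\begin{enumerate}
\item $|S^{cm}|\le\lambda^c|S^m|$ for all integers $m\ge n$ and $c\ge1$;
\item $\Gamma$ has a subgroup of index at most $h$ which, modulo a finite normal subgroup, is nilpotent of rank at most $h$.
\end{enumerate}
\end{theorem}

\subsection{Homogeneous limits}

We use the following form of the theorem of Montgomery and Zippin; see \cite{GromovPoly}. Let $Z$ be a proper geodesic space of finite dimension whose isometry group is transitive. Then $\mathrm{Isom}(Z)$ is a Lie group with finitely many components, and $Z$ is a manifold.

\begin{theorem}[\cite{Zamora}]\label{zam}
Let $Z_i$ be simply connected proper geodesic spaces with discrete groups of isometries $\Gamma_i$ such that $\diam(Z_i/\Gamma_i)\to0$. Suppose that $(Z_i,z_i)$ converges in the pointed Gromov--Hausdorff sense to a semi-locally simply connected space $Z$. Then $Z$ is a simply connected nilpotent Lie group with a left-invariant metric. In particular, $Z$ is contractible.
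\end{theorem}

\subsection{Infranilmanifolds}

\begin{theorem}\label{infra}
Let $\Gamma$ be a finitely generated torsion-free group with a nilpotent subgroup of index at most $h$.
\begin{enumerate}
\item $\Gamma$ is the fundamental group of a closed infranilmanifold of dimension $\rank\Gamma$, whose holonomy has order at most $h!$.
\item Every closed aspherical topological manifold with fundamental group $\Gamma$ is homeomorphic to this infranilmanifold.
\end{enumerate}
\end{theorem}

For (1) see \cite{Dekimpe}. Part (2) is due to \cite{FH} in dimensions at least five and to \cite{FQ} in dimension four. In dimension three it follows from geometrization.

A nilmanifold of dimension $m$ is an iterated circle bundle, so its total Betti number over any field is at most $2^m$. By the Hochschild--Serre spectral sequence, the total Betti number of an infranilmanifold is therefore bounded in terms of its dimension and the order of its holonomy.

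\subsection{Tame covers}\label{covers}

In this subsection, $X$ is a $d$-space which is $(K,\rho)$-tame at $x$ above the scale $\delta$. Let $(Y,y)$ be the cover in Definition~\ref{tame} and $G$ its deck group. Put
$$
G_t=\{g\in G: d(y,gy)<t\}.
$$
For $t<1$ the ball $B_t(y)$ has compact closure, so $G_t$ is finite.

If $gy$ and $g'y$ lie in a set of diameter less than $t$, then $g^{-1}g'\in G_t$. Thus (D) gives
\begin{equation}\label{orbit}
|G_{2t}|\le K|G_t|\qquad(\delta\le t<1/2).
\end{equation}

Define $\rho_0(t)=t$ and $\rho_{i+1}(t)=\rho(\rho_i(t)+t)$. For each $i$ we have $\rho_i(t)\to0$ as $t\to0$.

\begin{lemma}[Extension lemma]\label{ext}
Let $\theta:\Gamma\to G$ be a homomorphism. Let $Q$ be a regular CW complex of dimension at most $k$, with $\Gamma$ acting freely on its cells. Let $t\ge\delta$ with $\rho_k(t)\le1$.

Suppose that each cell $\sigma$ is assigned, $\theta$-equivariantly, a point $c(\sigma)\in Gy$, and that $d(c(\sigma),c(\tau))\le t$ whenever $\tau$ is a face of $\sigma$. Suppose that a $\theta$-equivariant map to $Y$ is given on an invariant subcomplex, possibly empty, and that it sends each cell $\sigma$ into $B_t(c(\sigma))$.

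Then this map extends to a $\theta$-equivariant map $Q\to Y$ sending each cell $\sigma$ into $B_{\rho_k(t)}(c(\sigma))$.
\end{lemma}

\begin{proof}
Send each remaining vertex $\sigma$ to $c(\sigma)$. Suppose the map is defined on the $i$-skeleton, with the bound $\rho_i(t)$. The boundary of an $(i+1)$-cell $\sigma$ is then sent into $B_{\rho_i(t)+t}(c(\sigma))$. By (C), the map extends over $\sigma$ with image in $B_{\rho_{i+1}(t)}(c(\sigma))$. We do this for one remaining cell in each orbit and extend equivariantly.
\end{proof}

\begin{lemma}[No small subgroups]\label{nss}
If $t\ge\delta$ and $\rho_{d+2}(t)\le1$, then $G_t$ contains no nontrivial finite subgroup.
\end{lemma}

\begin{proof}
Otherwise $G_t$ contains a subgroup $F$ of prime order $p$. Let $k\in\{d+1,d+2\}$ be odd. Let $F$ act freely and linearly on $S^k$, with an invariant triangulation. Assign points of $Fy$ equivariantly to the simplices. Lemma~\ref{ext} gives an $F$-equivariant map $S^k\to Y$.

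The group $F$ acts freely on $Y$, so the classifying map $S^k/F\to BF$ factors up to homotopy through $Y/F$. This classifying map is nonzero on $H^k(\,\cdot\,;\mathbb Z/p)$. But $Y/F$ is a metric space locally homeomorphic to $X$. It is therefore an ANR of dimension at most $d$, and it has no cohomology in degree $k$. This is a contradiction.
\end{proof}

\section{Rips complexes of groups of polynomial growth}

Fix $K$, and put $\kappa=\log_2K$ and $K_1=3^{\kappa+1}$. Let $n_0,\lambda,h$ be given by Theorem~\ref{growth}. Choose an integer $I\ge1$ with $3^I\ge Kn_0^\kappa$, and put $n_1=3^In_0$. All these numbers depend only on $K$.

\begin{defn}
For $\ell\ge3$, let $\mathcal G(\ell)$ be the class of pairs $(\Gamma,S)$ such that:
\begin{enumerate}
\item $S\ni e$ is a finite symmetric generating set of $\Gamma$;
\item $\Gamma$ has a presentation on $S$ with relators of length at most $\ell$;
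\item $|S^{3n}|\le K_1|S^n|$ for some $n\in[n_0,n_1]$.
\end{enumerate}
\end{defn}

No bound on $|S|$ is assumed. We give $\Gamma$ the left-invariant word metric, and in this section balls in $\Gamma$ are closed.

The Rips complex $P_a=P_a(\Gamma)$ has as simplices the finite subsets of $\Gamma$ of diameter at most $a$. A map into $P_a$ is \emph{supported} in a set $B\subset\Gamma$ if its image lies in the full subcomplex spanned by $B$.

\begin{theorem}\label{rips}
Fix $K$ and $\ell$.
\begin{enumerate}
\item For all $j\ge0$ and $a\ge1$ there is $b=b(K,\ell,j,a)\ge a$ such that, for every $(\Gamma,S)\in\mathcal G(\ell)$, every map $S^j\to P_a$ is null-homotopic in $P_b$.
\item There is $m=m(K,\ell)$ such that, for every $(\Gamma,S)\in\mathcal G(\ell)$, every finite subgroup of $\Gamma$ has a conjugate contained in $S^m$.
\end{enumerate}
\end{theorem}

We first identify the scaling limits.

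\begin{lemma}\label{limit}
Let $(\Gamma_i,S_i)\in\mathcal G(\ell)$ and $R_i\to\infty$. Then a subsequence of $(\Gamma_i,R_i^{-1}d,e)$ converges to a proper geodesic space $Z$ which is a contractible manifold. The group $\mathrm{Isom}(Z)$ is a transitive Lie group with finitely many components.
\end{lemma}

\begin{proof}
By Theorem~\ref{growth}(1), the groups $\Gamma_i$ are uniformly doubling at all radii larger than a fixed multiple of $n_1$. So a subsequence converges to a proper, geodesic, doubling space $Z$. This space is homogeneous and has finite dimension. The theorem of Montgomery and Zippin gives every assertion except contractibility.

Attach a round hemisphere to the Cayley graph of $\Gamma_i$ along each relator loop. The result is a simply connected proper geodesic space. It contains the Cayley graph isometrically and lies within distance $\ell$ of it. After rescaling by $R_i^{-1}$, these spaces converge to $Z$, and Theorem~\ref{zam} applies.
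\end{proof}

\begin{proof}[Proof of Theorem~\ref{rips}(2)]
For a finite subgroup $F\le\Gamma$, put $R(F)=\min_{z\in\Gamma}\diam(Fz)$. After conjugating $F$, we may assume that the minimum is attained at $e$. Then $F\subset S^{R(F)}$, so it suffices to bound $R(F)$.

Suppose that $R_i=R(F_i)\to\infty$, and pass to the limit $Z$ of Lemma~\ref{limit}. Along a subsequence, the groups $F_i$ converge to a closed group $F_\infty\le\mathrm{Isom}(Z)$ with a bounded orbit. Thus $F_\infty$ is compact. Every orbit of $F_\infty$ has diameter at least $1$.

Let $H$ be a point stabilizer in $\mathrm{Isom}(Z)$, and let $H'\supset H$ be a maximal compact subgroup. The closed manifold $H'/H$ is homotopy equivalent to $Z$, so it is a point. Hence the stabilizers are maximal compact subgroups. All maximal compact subgroups are conjugate, so $F_\infty$ fixes a point. This is a contradiction.
\end{proof}

The next lemma fills a large sphere by cells which are small compared with the sphere.

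\begin{lemma}[Coarse filling]\label{coarse}
Given $K,\ell,j,a$ and $\eta>0$, there are $R_0$ and $C_0\ge2$ with the following property. Let $(\Gamma,S)\in\mathcal G(\ell)$ and $R\ge R_0$. Let $f:T\to P_a$ be a simplicial map from a triangulated $j$-sphere, supported in $B_R(z)$.

Then there are a triangulated $(j+1)$-disc $\Delta$, whose boundary is a subdivision of $T$, and a map $v$ from the vertices of $\Delta$ to $B_{C_0R}(z)$ such that:
\begin{enumerate}
\item $\diam v(\sigma)\le\eta R$ for every simplex $\sigma$ of $\Delta$;
\item for every boundary vertex $w$, we have $v(w)=f(w')$ for some vertex $w'$ of the smallest simplex of $T$ containing $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, for each $i$ there is a counterexample $f_i:T_i\to P_a(\Gamma_i)$ with $z=e$, $R_i\ge i$ and $C_0=i$. Pass to the limit $Z$ of Lemma~\ref{limit}, with base point $o$.

Send the vertices of $T_i$ to $Z$ by $f_i$ followed by a Gromov--Hausdorff approximation. The images of adjacent vertices are at a distance tending to zero. Since $Z$ is a homogeneous manifold, it is uniformly locally contractible. We can therefore extend the vertex map, skeleton by skeleton, to a continuous map $g_i:T_i\to B_2(o)$. The diameters of the images of simplices tend to zero uniformly.

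Since $Z$ is proper and contractible, $B_2(o)$ contracts in some ball $B_{C'}(o)$. Extend $g_i$ over the cone on $T_i$ with values in this ball. Subdivide the cone so that the image of each simplex has diameter less than $\eta/2$.

At an interior vertex $w$, let $v(w)\in\Gamma_i$ be a point approximating $g_i(w)$. At boundary vertices, define $v$ as in (2). For large $i$, property (1) holds and $v$ takes values in $B_{(C'+1)R_i}(e)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rips}(1)]
We prove the following two statements by simultaneous induction on $j$. All constants are uniform over $\mathcal G(\ell)$.

\smallskip
\noindent$(\mathrm E_j)$ There are $a_*,c_*\ge1$ with the following property. Every map $v$ from the vertices of a simplicial complex $T$ of dimension at most $j$ to $\Gamma$ extends to a continuous map $\hat v:T\to P_{a_*}$. On each simplex $\sigma$, the map $\hat v$ is supported in the $c_*(1+\diam v(\sigma))$-neighborhood of $v(\sigma)$.

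\smallskip
\noindent$(\mathrm F_j)$ For every $a$ there are $b\ge a$ and $c$ with the following property. Every map $S^j\to P_a$ supported in a ball $B_R(z)$, with $R\ge1$, has a null-homotopy in $P_b$ supported in $B_{cR}(z)$.

\smallskip
The statement $(\mathrm E_0)$ is trivial. The statements $(\mathrm E_j)$ and $(\mathrm F_j)$ together imply $(\mathrm E_{j+1})$. Indeed, for a $(j+1)$-simplex $\sigma$, the map $\hat v|_{\partial\sigma}$ is supported in the ball of radius $(c_*+1)(1+\diam v(\sigma))$ about a point of $v(\sigma)$. We fill it using $(\mathrm F_j)$ with $a=a_*$.

It remains to deduce $(\mathrm F_j)$ from $(\mathrm E_j)$. We may assume that $a\ge a_*$. Put
$$
\eta=\frac1{8c_*},\qquad b_0=a+2c_*(1+a).
$$
Let $R_0,C_0$ be given by Lemma~\ref{coarse}, and enlarge $R_0$ so that $R_0\ge\max\{b_0,8c_*\}$. We claim that
$$
b=2R_0,\qquad c=2C_0
$$
work. We argue by induction on the least integer $i\ge0$ with $R\le2^iR_0$.

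If $R\le R_0$, then $B_R(z)$ spans a simplex of $P_b$, and the claim is clear.

Let $R>R_0$, and let $f:S^j\to P_a$ be supported in $B_R(z)$. After a homotopy with the same support, $f$ is simplicial on a triangulation $T$. Take $\Delta$ and $v$ from Lemma~\ref{coarse}. Use $(\mathrm E_j)$ to extend $v$ to a map $\hat v$ from the $j$-skeleton of $\Delta$ to $P_{a_*}$.

Let $\tau$ be a simplex of $T$. By Lemma~\ref{coarse}(2), both $f|_\tau$ and $\hat v|_\tau$ are supported in the $c_*(1+a)$-neighborhood of the vertex set of $f(\tau)$. This neighborhood has diameter at most $b_0$. So the straight line homotopy joins $f$ to $\hat v|_{\partial\Delta}$ in $P_{b_0}\subset P_b$, and it is supported in $B_{2R}(z)$.

Now let $\sigma$ be a $(j+1)$-simplex of $\Delta$. The map $\hat v|_{\partial\sigma}$ takes values in $P_{a_*}\subset P_a$. It is supported in a ball centered in $B_{C_0R}(z)$, of radius
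$$
\eta R+c_*(1+\eta R)\le R/2 .
$$
By the inductive hypothesis it has a null-homotopy in $P_b$, supported in the ball about $z$ of radius $C_0R+cR/2=cR$. These null-homotopies extend $\hat v$ over $\Delta$, which proves $(\mathrm F_j)$.

Every map $S^j\to P_a$ is supported in some ball, so the theorem follows.
\end{proof}

\section{Proof of Theorem A: construction of an infranilmanifold}

We keep the notation of Section~\ref{covers} and the constants $\kappa,K_1,n_0,n_1,h$ of Section~3. Define
$$
\ell_0=6n_1,\qquad \ell_{i+1}=\max\{\ell_i,\,m(K,\ell_i)\}\quad(0\le i\le h),
$$
where $m(K,\ell)$ comes from Theorem~\ref{rips}(2). These numbers depend only on $K$. We will impose finitely many upper bounds on $\delta$, each depending only on $d,K,\rho,r$.

\subsection{The group of short loops and short relations}

Put $S=G_{2\delta}$. For $\ell\ge\ell_0$, let $\Gamma_\ell$ be the group with generating set $S$ whose relators are all words of length at most $\ell$ that are trivial in $G$.

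There is a homomorphism $\theta:\Gamma_\ell\to G$ which is the identity on $S$. It is injective on $S^j$ whenever $2j\le\ell$. For $\ell\le\ell'$ there is a natural surjection $\Gamma_\ell\to\Gamma_{\ell'}$.

\begin{lemma}\label{class}
If $12n_1\delta<1$, then $(\Gamma_\ell,S)\in\mathcal G(\ell)$ for all $\ell\ge\ell_0$.
\end{lemma}

\begin{proof}
For $j\le3n_1$, the cardinality of $S^j$ is the same in $\Gamma_\ell$ as in $G$. In $G$ we have $S^j\subset G_{2j\delta}$, so \eqref{orbit} gives
$$
|S^j|\le K^{\lceil\log_2j\rceil}|S|\le Kj^\kappa|S| .
$$
Suppose that $|S^{3n}|>K_1|S^n|$ for each $n=3^in_0$ with $0\le i<I$. Then
$$
|S^{n_1}|>3^{I(\kappa+1)}|S|\ge Kn_1^\kappa|S|,
$$
which is a contradiction.
\end{proof}

\begin{lemma}\label{torsion}
If $\delta$ is small enough, then $\Gamma_{\ell_{i+1}}$ is torsion-free for some $0\le i\le h$.
\end{lemma}

\begin{proof}
Assume that $\rho_{d+2}(2\ell_{h+1}\delta)\le1$. We first show that, for each $i\le h$, the surjection $\Gamma_{\ell_i}\to\Gamma_{\ell_{i+1}}$ kills every finite subgroup $F$.

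By Theorem~\ref{rips}(2), we may assume after conjugation that $F\subset S^{\ell_{i+1}}$. Then $\theta(F)$ is a finite subgroup contained in $G_{2\ell_{h+1}\delta}$, so it is trivial by Lemma~\ref{nss}. Thus each element of $F$ is represented by a word of length at most $\ell_{i+1}$ that is trivial in $G$. Such a word is a relator of $\Gamma_{\ell_{i+1}}$.

By Theorem~\ref{growth}(2), the $h+2$ groups $\Gamma_{\ell_0},\dots,\Gamma_{\ell_{h+1}}$ are virtually nilpotent of rank at most $h$. Their ranks do not increase, so two consecutive ones have the same rank. The surjection $\Gamma_{\ell_i}\to\Gamma_{\ell_{i+1}}$ between these two has finite kernel.

A finite subgroup of $\Gamma_{\ell_{i+1}}$ therefore has finite preimage. We have just seen that this preimage is killed, so the subgroup is trivial.
\end{proof}

Fix this torsion-free group and call it $\Gamma$. Then $(\Gamma,S)\in\mathcal G(\ell_{h+1})$. By Theorem~\ref{growth}(2), $\Gamma$ has a nilpotent subgroup of index at most $h$ and rank at most $h$.

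Theorem~\ref{infra} gives an infranilmanifold $N$ with $\pi_1(N)=\Gamma$. Its dimension is at most $h$ and its holonomy has order at most $h!$. Triangulate $N$, and let $\widetilde N$ be its universal cover. Since $\Gamma$ is torsion-free, it acts freely on the simplices of every Rips complex $P_a=P_a(\Gamma)$.

\subsection{Mapping the ball to the Rips complex}

The ball $B_\delta(x)$ is an ANR of dimension at most $d$. It is therefore dominated by the nerve of a fine open cover of multiplicity at most $d+1$; see \cite{Hu}. That is, there are a simplicial complex $Q$ with $\dim Q\le d$ and maps
$$
g:B_\delta(x)\to Q,\qquad f:Q\to B_\delta(x),\qquad f\circ g\simeq\mathrm{id}.
$$
It suffices to show that $f$, viewed as a map into $B_r(x)$, factors through $N$ up to homotopy.

Every point of $B_\delta(x)$ has an evenly covered neighborhood with a sheet in $B_\delta(y)$. After subdividing $Q$, we can therefore choose for each vertex $w$ a lift
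$$
f_w:\overline{\mathrm{star}}(w)\to B_\delta(y)
$$
of $f$. For an edge $ww'$, there is a unique $s_{ww'}\in G$ such that $f_w=s_{ww'}f_{w'}$ on all simplices containing that edge. Both lifts take values in $B_\delta(y)$, so $s_{ww'}\in S$.

On a triangle we have $s_{ww'}s_{w'w''}=s_{ww''}$ in $G$. This relation has length three, so it also holds in $\Gamma$. The elements $s_{ww'}$ thus define a principal $\Gamma$-cover $\hat Q\to Q$. Its vertices are the pairs $(\gamma,w)$, and its edges join $(\gamma,w)$ to $(\gamma s_{ww'},w')$.

We obtain two maps on $\hat Q$:
\begin{enumerate}
\item the $\Gamma$-equivariant simplicial map $s:\hat Q\to P_1$ given by $s(\gamma,w)=\gamma$;
\item the $\theta$-equivariant lift $\hat f:\hat Q\to Y$ of $f$ which equals $\theta(\gamma)f_w$ on the star of $(\gamma,w)$.
\end{enumerate}
By construction,
\begin{equation}\label{near}
\hat f(\sigma)\subset B_\delta\big(\theta(s(u))y\big)\quad\text{for every simplex }\sigma\text{ and every vertex }u\text{ of }\sigma .
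\end{equation}

\subsection{The factorization}

Put $k=\max\{h,d+1\}$. Since $\widetilde N$ is contractible, there is an equivariant cellular map $q:\hat Q\to\widetilde N$.

\begin{lemma}\label{through}
There is an integer $b=b(d,K)$ with the following property. There is an equivariant cellular map $\iota:\widetilde N\to P_b$ such that $s$ and $\iota\circ q$ are equivariantly homotopic in the $k$-skeleton of $P_b$.
\end{lemma}

\begin{proof}
Map the vertices of $\widetilde N$ equivariantly to $\Gamma$. Suppose that $\iota$ has been defined on the $j$-skeleton with values in $P_a$. By Theorem~\ref{rips}(1), it extends over one $(j+1)$-cell in each orbit, with values in $P_{a'}$ for $a'=b(K,\ell_{h+1},j,a)$. We extend equivariantly. After at most $h$ steps we obtain $\iota$.

The same procedure, applied to the cells of $\hat Q\times[0,1]$ relative to the two ends, gives the homotopy in at most $d+1$ further steps. All maps can be taken cellular, and then they take values in the $k$-skeleton.
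\end{proof}

\begin{proof}[Proof of Theorem A]
Put $t=2b\delta$ and $t'=\rho_k(t)+t$. Choose $\delta$ so small that the previous requirements hold and $\rho_k(t')\le r$.

Choose equivariantly a vertex $\gamma_\sigma$ of each simplex $\sigma$ of $P_b$, and put $c(\sigma)=\theta(\gamma_\sigma)y$. If $\tau$ is a face of $\sigma$, then $d(c(\sigma),c(\tau))\le t$. Lemma~\ref{ext} gives a $\theta$-equivariant map
$$
\beta:P_b^{(k)}\to Y,\qquad \beta(\sigma)\subset B_{\rho_k(t)}(c(\sigma)).
$$

We next compare $\hat f$ with $\beta\circ s$. Choose equivariantly a vertex $u_\sigma$ of each simplex $\sigma$ of $\hat Q$. Assign the point $\theta(s(u_\sigma))y$ to the three cells
$$
\sigma\times\{0\},\qquad\sigma\times\{1\},\qquad\sigma\times[0,1].
$$
By \eqref{near} and the bound on $\beta$, both $\hat f$ and $\beta\circ s$ send $\sigma$ into the $t'$-ball about this point. Apply Lemma~\ref{ext} to $\hat Q\times[0,1]$ with $t'$ in place of $t$. We obtain a $\theta$-equivariant homotopy from $\hat f$ to $\beta\circ s$ inside the $r$-neighborhood of $Gy$.

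By Lemma~\ref{through}, $\beta\circ s$ is $\theta$-equivariantly homotopic to $\beta\circ\iota\circ q$ inside the same neighborhood. This neighborhood projects into $B_r(x)$.

Passing to quotients, $q$ descends to a map $Q\to N$ and $\beta\circ\iota$ descends to a map $N\to B_r(x)$. Their composition is homotopic to $f$ in $B_r(x)$. Precomposing with $g$ completes the proof, with $C=h!$.
\end{proof}

\section{The almost flat theorem and Betti numbers}

\begin{proof}[Proof of Theorem B]
Let $\epsilon=\delta(d,K,\rho,1)$. Then $B_\epsilon(x)=B_1(x)=X$. By Theorem~A, the identity of $X$ factors through $N$ up to homotopy.

Hence $X$ is aspherical, and $\pi_1(X)$ embeds in $\pi_1(N)$. So $\pi_1(X)$ is finitely generated and torsion-free, and it has a nilpotent subgroup of index at most $C(K)$. An ANR has the homotopy type of a CW complex, so both assertions follow from Theorem~\ref{infra}.
\end{proof}

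\begin{proof}[Proof of Corollary~\ref{betti}]
Put $r_{d+1}=1/10$. For $j=d,\dots,0$, put
$$
r_j=\min\{r_{j+1}/4,\ \delta(d,K,\rho,r_{j+1}/2)\},
$$
and let $\epsilon=r_0/2$. Let $\{x_\alpha\}$ be a maximal $r_0$-separated subset of $X$.

Condition (D) descends to $X$. Iterating it shows that every unit ball contains at most $C_1(d,K,\rho)$ of the points $x_\alpha$. For a set $J$ of indices, write
$$
U_J^j=\bigcap_{\alpha\in J}B_{r_j}(x_\alpha).
$$
For each $j$, at most $2^{C_1}C_1\nu$ of these sets are nonempty.

If $U_J^j\ne\emptyset$, $j\le d$ and $\alpha\in J$, then
$$
U_J^j\subset B_{r_j}(x_\alpha)\subset B_{r_{j+1}/2}(x_\alpha)\subset U_J^{j+1}.
$$
By Theorem~A, the middle inclusion factors through an infranilmanifold whose total Betti number is bounded in terms of $K$. So the rank of $H_*(U_J^j;\mathbb F)\to H_*(U_J^{j+1};\mathbb F)$ is bounded in terms of $K$.

Gromov's lemma on nested covers \cite{Gromov81,Cheeger} states that, for $i\le d$, the rank of
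$$
H_i\Big(\bigcup_\alpha B_{r_0}(x_\alpha);\mathbb F\Big)\to H_i\Big(\bigcup_\alpha B_{r_{d+1}}(x_\alpha);\mathbb F\Big)
$$
is at most the sum of these ranks over all $J$ and $j$. Both unions equal $X$, and $X$ has no homology above degree $d$. The corollary follows.
\end{proof}

\section{Proof of Theorem C: aspherical manifolds}

We rescale so that $D=1$ and write $\Gamma=\pi_1(M)$. This group is torsion-free. Its finitely generated nilpotent subgroups have rank at most $n$.

In place of volume comparison we use the following theorem of Guth.

\begin{theorem}[\cite{Guth}]\label{guth}
There is $c_n>0$ such that the universal cover of every closed aspherical Riemannian $n$-manifold contains a point $p$ with $\vol B_1(p)\ge c_n$.
\end{theorem}

Fix such a point $p$, and put
$$
A=\{g\in\Gamma:d(p,gp)<3\},\qquad U=B_{3/2}(p).
$$
The translates of $U$ cover $\widetilde M$, and $gU$ meets $U$ exactly when $g\in A$. By \cite{Macbeath}, $\Gamma$ has a presentation with generating set $A$ and relators of length three.

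\subsection{The commensurated subgroup}

\begin{lemma}\label{comm}
There are $C_2=C_2(n,V)$ and a finitely generated commensurated nilpotent subgroup $L\le\Gamma$ such that $A$ meets at most $C_2$ left cosets of $L$.
\end{lemma}

\begin{proof}
Choose a maximal set $F\subset A^2$ such that the points $fp$, for $f\in F$, are at mutual distance at least $2$. The balls $B_1(fp)$ are disjoint and lie in $B_7(p)$. Hence $|F|\le V/c_n$. By maximality, $A^2\subset FA$. So $A$ is a $K_2$-approximate group, with $K_2=2V/c_n$.

Call a subgroup \emph{$j$-large} if $A$ meets at most $j$ of its left cosets. By Theorem~\ref{bgt}, there is a finitely generated nilpotent subgroup which is $C(K_2)$-large.

Let $H$ be $j$-large and let $g\in A$. The cosets of $gHg^{-1}$ met by $A$ correspond to the cosets of $H$ met by $Ag$. Since $Ag\subset FA$, there are at most $K_2j$ of them. Therefore $H\cap gHg^{-1}$ is $K_2j^2$-large.

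If this intersection has infinite index in $H$ for some $g\in A$, we replace $H$ by it. Each replacement lowers the rank, so the process stops after at most $n$ steps. It ends with a $C_2$-large subgroup $L$ such that $L\cap gLg^{-1}$ has finite index in $L$ for all $g\in A$. The set $A$ is symmetric and generates $\Gamma$, so $L$ is commensurated.
\end{proof}

The lower volume bound holds only at $p$. Nevertheless, $L$ controls the short loops at every point. Put
$$
\epsilon=\min\Big\{\frac1{4C_2},\ \frac{c_n}{C_2}\Big\}.
$$

\begin{lemma}\label{short}
Let $W\subset M$ be a connected open set of diameter less than $\epsilon$. Then the image of $\pi_1(W)$ in $\Gamma$ has a subgroup of index at most $C_2$ which is contained in a conjugate of $L$.
\end{lemma}

\begin{proof}
Take $x\in W$ and a lift $\tilde x$ with $d(\tilde x,p)\le1$. Every loop in $W$ based at $x$ is homotopic in $M$ to a product of loops of length less than $3\epsilon$. So, up to conjugation, the image of $\pi_1(W)$ lies in the group generated by
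$$
T=\{g\in\Gamma:d(\tilde x,g\tilde x)<3\epsilon\}.
$$
An element of $T^{C_2}$ moves $p$ by less than $2+3\epsilon C_2<3$. Thus $T^{C_2}\subset A$.

The number of left cosets of $L$ met by $T^j$ increases strictly with $j$, until $T^j$ meets all the cosets met by $\langle T\rangle$. If $\langle T\rangle$ met more than $C_2$ cosets, then so would $T^{C_2}$. This contradicts Lemma~\ref{comm}. Hence $[\langle T\rangle:\langle T\rangle\cap L]\le C_2$.
\end{proof}

\subsection{Nerves of invariant covers}

Let $\mathcal W$ be a locally finite open cover of $\widetilde M$ which is indexed equivariantly by a $\Gamma$-set, and let $P$ be its nerve. An equivariant partition of unity gives an equivariant map $\widetilde M\to P$. Its graph is a section of
$$
(\widetilde M\times P)/\Gamma\to M .
$$
Since $\widetilde M$ is contractible, it follows that $H_*(M;\mathbb F)$ is a direct summand of the equivariant homology $H^\Gamma_*(P;\mathbb F)$.

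Using ordered chains on $P$, we have a spectral sequence \cite[Chapter VII]{Brown}
\begin{equation}\label{ss}
E^1_{a,b}=\bigoplus_{\sigma}H_b(\Gamma_\sigma;\mathbb F)\ \Longrightarrow\ H^\Gamma_{a+b}(P;\mathbb F).
\end{equation}
Here $\sigma$ runs over the orbits of ordered $(a+1)$-tuples of vertices that span a simplex, and $\Gamma_\sigma$ is the intersection of their stabilizers. If $\Gamma$ preserves an ordering of the vertices of each simplex, we may use only the strictly increasing tuples.

\begin{proof}[Proof of Theorem C]
(1) Cover $\widetilde M$ by the sets $gLU$, indexed by the cosets $gL$. If $gLU$ meets $U$, then $gL$ meets $A$. Every point of $\widetilde M$ has a translate in $U$. So every simplex of the nerve has a translate whose vertices are among the at most $C_2$ cosets that meet $A$.

There are therefore at most $C_2^{a+1}$ orbits of $(a+1)$-tuples. Each $\Gamma_\sigma$ lies in a conjugate of $L$, so it is the fundamental group of a nilmanifold of dimension at most $n$. By \eqref{ss},
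$$
\sum_{j=0}^n b_j(M;\mathbb F)\le 2^n\sum_{a=0}^nC_2^{a+1}.
$$

\smallskip
(2) Take an open cover of $M$ of multiplicity at most $k+1$ by sets of diameter less than $\epsilon$. Passing to components and then to a finite subcover, we may assume that it consists of connected sets $W_1,\dots,W_m$. Cover $\widetilde M$ by the components of their preimages.

The nerve has dimension at most $k$. The vertices of each simplex lie over distinct sets $W_i$, so they are ordered in a $\Gamma$-invariant way. The stabilizer of a vertex is conjugate to the image of some $\pi_1(W_i)$.

By Lemma~\ref{short} and Theorem~\ref{infra}, each $\Gamma_\sigma$ is the fundamental group of an infranilmanifold of dimension at most $\rank L$. So \eqref{ss} shows that $H_j(M;\mathbb Z/2)=0$ for $j>k+\rank L$. Since $H_n(M;\mathbb Z/2)\ne0$, we get $\rank L\ge n-k$.

\smallskip
(3) Lemma~\ref{short} with $W=M$ gives $[\Gamma:L]\le C_2$. Now apply Theorem~\ref{infra}.

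\smallskip
(4) If $L$ is trivial, then $|A|\le C_2$. The projection $B_1(p)\to M$ is at most $|A|$-to-one, so
$$
\vol(M)\ge c_n/C_2\ge\epsilon .
$$
Moreover, $\Gamma$ has a presentation with at most $C_2$ generators and with relators of length three. The number of such groups is bounded in terms of $C_2$, and $\Gamma$ determines the homotopy type of $M$.
\end{proof}

\end{document}
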